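\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\def \d {\delta}
\def \QQ {\mathbb Q}
\def \CC {\mathbb C}
\def \alg {\mathrm{alg}}
\def \g {\mathfrak g}
\def \n {\mathfrak n}
\def \p {\mathfrak p}
\def \q {\mathfrak q}
\def \m {\mathfrak m}
\def \G {\mathcal G}
\def \N {\mathcal N}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[The inverse problem of differential Galois theory]{The inverse problem of differential Galois theory over arbitrary fields of constants}
\author{Claude}
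\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every connected algebraic group over a field $k$ of characteristic zero is shown to be a differential Galois group over $k(x)$, and over every nonconstant differential field, in any number of derivations, that is finitely generated over its field of constants $k$. This includes $\QQ(x)$. For disconnected groups, and for embedding problems, the only obstruction over $k(x)$ is the existence of a geometrically connected torsor. The same method solves the inverse problem for Pillay's generalized strongly normal extensions over the algebraic closure of an ordinary differential function field.
\end{abstract}

\maketitle

\section*{Introduction}

Kolchin \cite{Ko} attaches to each strongly normal extension of a differential field $K$ of characteristic zero an algebraic group over the field of constants $k$. The linear groups correspond to the Picard-Vessiot extensions. The inverse problem asks which groups occur over a given $K$, the basic case being $k(x)$ with the derivation $d/dx$. When $k$ is algebraically closed every linear algebraic group occurs, by work of Kovacic \cite{Kov}, Tretkoff and Tretkoff \cite{TT}, Mitschi and Singer \cite{MS} and Hartmann \cite{Ha}. In this case the absolute differential Galois group is even free \cite{FW}.

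Much less is known for other fields of constants. Dyckerhoff \cite{Dy} realized all linear algebraic groups over $\mathbb R(x)$. Using patching, Bachmayr, Harbater and Hartmann \cite{BHH} did so when $k$ is a Laurent series field. Together with Pop \cite{BHHP} they treated large fields of infinite transcendence degree, for which they also solved the split embedding problems. Some restriction on $k$ is to be expected, since for finite groups the question is the regular inverse problem of classical Galois theory. To our knowledge, however, it has been open even whether every \emph{connected} linear algebraic group over $\QQ$ occurs over $\QQ(x)$.

The question also arises for the generalized strongly normal extensions of Pillay \cite{Pi,Pi2} and Le\'on S\'anchez \cite{LS}, whose Galois groups are differential algebraic groups. In these theories a connected group is realized over a base field that is built for the purpose (see \cite{LS}, Propositions 2.8 and 6.2). The study of a prescribed base field was begun by Marker and Pillay \cite{MP}.

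We show that the derivation contributes no obstruction. Let $K$ be an ordinary differential function field, such as $k(x)$, with an arbitrary field of constants $k$. Let $G$ be an algebraic group over $k$, not necessarily linear or connected. Then \emph{the function field of every $G$-torsor over $K$ that is connected over $Kk^\alg$ can be made into a strongly normal extension with Galois group $G$}. The corresponding statement holds for embedding problems, and the condition is necessary (Theorem~\ref{embed}).

It follows that \emph{every connected algebraic group over $\QQ$ is a differential Galois group over $\QQ(x)$}. More generally, connected groups occur over every finitely generated nonconstant differential field with any number of derivations (Theorem~\ref{partial}). For any $k$, all algebraic groups occur over $k(x)$ as soon as the finite ones do. The theorems of \cite{BHHP} hold for all large fields and for non-linear groups (Corollary~\ref{large}). Finally, over the algebraic closure $F$ of an ordinary differential function field, \emph{a connected finite-dimensional differential algebraic group is a Galois group if and only if it acquires no new points in the differential closure of $F$} (Theorem~\ref{pillay}). We prove nothing new about finite groups, and we do not consider infinite-dimensional ones.

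The connections on a torsor form a finite-dimensional affine space over $K$, so their polar parts can be prescribed at finitely many places. We use places with large residue fields, over which the group and the torsor split; this removes the arithmetic of $k$ from the problem. We then exhibit polar parts that force the Galois group to be the whole group, whatever happens elsewhere. Forcing a Galois group by local data is an old idea, and the closest precedent is the construction of Cook, Mitschi and Singer \cite{CMS} for semisimple-by-finite groups over algebraically closed constants. One of our polar parts is modelled on the connection of Frenkel and Gross \cite{FG}, and the induction through normal subgroups goes back to \cite{Kov}. For the language of differential torsors see \cite{BHHW} and \cite{LM}.

Section 1 recalls D-groups and their torsors. In Section 2 we construct the places, and in Section 3 we carry out the local computations. These are combined in Section 4, and the applications to the inverse problem are in Section 5. Section 6 contains explicit equations, among them one for each connected reductive group over $\QQ$.

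\section{Preliminaries on D-torsors}

All fields have characteristic zero. Varieties are reduced but may be reducible, and algebraic groups need not be linear or connected. Reductive groups are linear and connected. Let $K$ be a field with commuting derivations $\Pi=\{\d_1,\dots,\d_m\}$ and constants $k$. We write $K^\alg$ for its algebraic closure and $\bar K$ for its differential closure. Recall that $\bar K$ embeds over $K$ in every differentially closed extension, that its field of constants is $k^\alg$, and that its tuples have isolated types over $K^\alg$.

A \emph{D-variety} over $K$ is a variety $X$ with commuting derivations of its structure sheaf that extend $\Pi$. This is the case $\Delta=\emptyset$ of \cite{LS}, \S3. A point of $X$ in a differential field $M\supseteq K$ is \emph{sharp} if evaluation at it commutes with the derivations, and $X^\sharp(M)$ is the set of such points. A \emph{D-subvariety} is a closed subvariety whose ideal is stable under the derivations. Components and reduced intersections of D-subvarieties are D-subvarieties, as are closures of images and reduced preimages under D-morphisms. The set $X^\sharp(\bar K)$ is Zariski dense (\cite{LS}, Proposition 3.10), and the Zariski closure of any set of sharp points is a D-subvariety.

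A variety over $k$ gives a \emph{constant} D-variety, whose sharp points are its points in the constants. If $k$ is algebraically closed, its D-subvarieties are therefore defined over $k$. A \emph{D-group} is a group object among D-varieties.

\begin{definition}
Let $G$ be a D-group and $Z$ a right $G$-torsor, both over $K$, and let $M$ be a differential field extension of $K$.
\begin{enumerate}
\item A \emph{connection} on $Z$ is a D-variety structure for which the action $Z\times G\to Z$ is a D-morphism.
\item The connection \emph{reduces over $M$} to a D-subgroup $H$ of $G_M$ if some D-subvariety of $Z_M$ is a torsor under $H$.
\item It is \emph{full over $M$} if $Z_M$ has no proper nonempty D-subvariety.
\item $M$ is \emph{$G$-closed} if $G^\sharp(\bar M)=G^\sharp(M)$.
\end{enumerate}
\end{definition}

Given $G$, let $K^\sharp$ be the subfield of $\bar K$ generated by $K$, $k^\alg$ and $G^\sharp(\bar K)$. It is a $G$-closed differential field, since its differential closure embeds over it in $\bar K$. If $G$ is constant then $K^\sharp=Kk^\alg$. The next two statements are known; we give them in the form that we need.

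\begin{lemma}\label{min}
If $M$ is $G$-closed, every minimal nonempty D-subvariety $Y$ of $Z_M$ is a torsor under a D-subgroup of $G_M$. In particular, a connection that reduces over $M$ to no proper D-subgroup is full over $M$.
\end{lemma}
\begin{proof}
Let $H$ be the stabilizer of $Y$. If $y,y'\in Y^\sharp(\bar M)$, then $y'=yg$ with $g\in G^\sharp(\bar M)=G^\sharp(M)$. So $Yg$ is a minimal D-subvariety of $Z_M$ that meets $Y$, and hence $g\in H$. By density, the division map $Y\times Y\to G$ has image $H$. Thus $Y$ is an $H$-torsor, and $H$ is a D-subgroup because division is a D-morphism.
\end{proof}

Strong normality is meant in the sense of \cite{Ko}, Chap.~VI, where the field of constants is arbitrary.

\begin{proposition}\label{sn}
Let $G$ be an algebraic group over $k$. The strongly normal extensions of $K$ with Galois group $G$ are the fields $K(Z)$, where $Z$ is a $G$-torsor with a connection that is full over $Kk^\alg$. If $G$ is linear, they are Picard-Vessiot extensions.
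\end{proposition}
\begin{proof}
Let $C$ be the field of constants of a universal extension of $K$. Suppose the connection is full. Then $Z$ is irreducible over $Kk^\alg$, so $k$ is algebraically closed in $L=K(Z)$. A constant $c\in L\setminus k$ would be transcendental over $K$, and for suitable $\lambda\in k$ the equation $c=\lambda$ would give a proper nonempty D-subvariety. So $L$ has constants $k$. Let $z\in Z^\sharp(L)$ be the generic point. The sharp points are the $zg$ with $g\in G(C)$, and by fullness all are generic. The differential $K$-embeddings of $L$ are therefore exactly the maps $z\mapsto zg$. Hence $L$ is strongly normal with Galois group $G$. If $G\leq GL_n$, the induced $GL_n$-torsor is trivial by Hilbert's Theorem 90, so $L$ is generated by a fundamental matrix of a linear system.

Conversely, by Kolchin's torsor theorem (\cite{Ko}, Chap.~VI, \S10), a strongly normal extension with group $G$ is generated by a sharp point $z$ of a $G$-torsor with connection, on which the Galois group acts by $z\mapsto zg$. All sharp points are then conjugate over $KC$, so the connection is full.
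\end{proof}

From now on there is one derivation $\d$, unless we say otherwise. Let $\g=\Lie G$. The \emph{logarithmic derivative} $\ell y\in\g\otimes M$ of a point $y\in G(M)$ is the right translate to the identity of the tangent vector
$$\phi\mapsto \d(\phi(y))-(\d\phi)(y).$$
It vanishes exactly at the sharp points and satisfies $\ell(gy)=\ell g+\Ad_g\ell y$ (see \cite{LS}, \S5). A closed subgroup $H$ is a D-subgroup if and only if $\ell$ maps $H(\bar K)$ into $\Lie H\otimes\bar K$. For a constant matrix group, $\ell y=(\d y)y^{-1}$.

The derivation preserves the ideal $\m$ of the identity, and so $\g=(\m/\m^2)^*$ is a differential module. Its derivation $\partial$ is the differential of $\ell$ at the identity, and the Lie algebra of a D-subgroup is a submodule. If $G$ is commutative then $\ell$ is a homomorphism. In that case, for a vector subgroup $U$ identified with its Lie algebra, we have
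\begin{equation}\label{vec}
\ell u=\partial u\quad\text{for all } u\in U(M)
\end{equation}
(cf.\ \cite{BP}). Indeed, in linear coordinates $\ell u-\d u$ is a regular homomorphism of vector groups, so it is linear and equals its differential.

The connections on $Z$ form an affine space under the $K$-vector space $\ad(Z)$ of $G$-invariant vector fields. This affine space is nonempty: trivialize $Z$ over a finite Galois extension and average the conjugates of a connection. For $A\in\g$ we write $(G,A)$ for the trivial torsor with the connection whose sharp points are the solutions of $\ell y=A$. Left multiplication by $g\in G(K)$ is an isomorphism from $(G,A)$ to $(G,\ell g+\Ad_gA)$, called a \emph{gauge transformation}.

Let $N$ be a normal D-subgroup. A connection $\nabla$ on $Z$ preserves $N$-invariant functions, so it induces one on the $G/N$-torsor $Z/N$. Let $\ad_N(Z)$ be the kernel of the surjection $\ad(Z)\to\ad(Z/N)$. A point $z\in Z(M)$ gives an isomorphism $\alpha\mapsto\alpha_z$ from $\ad_N(Z)\otimes M$ to $\Lie N\otimes M$. If $z$ is sharp for $\nabla$, then
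\begin{equation}\label{fibre}
y\mapsto zy\ \text{ identifies } (N_M,\alpha_z)\text{ with a D-subvariety of }(Z_M,\nabla+\alpha).
\end{equation}

By a \emph{vector extension} we mean a commutative extension of an abelian variety by a vector group, either of which may be trivial. By Chevalley's theorem these are the connected commutative groups that contain no nontrivial torus.

\begin{lemma}\label{dev}
Let $N$ be a connected D-group that is neither reductive nor a vector extension. Then $N$ has a proper nontrivial connected D-subgroup that is stable under all automorphisms of the algebraic group $N_{K^\alg}$.
\end{lemma}
\begin{proof}
If $N$ is commutative, take its maximal torus $T$. The map $T\to\Lie N/\Lie T$ induced by $\ell$ is a regular homomorphism, hence zero. If $N$ is solvable but not commutative, take its derived group, which is the closure of the derived group of $N^\sharp(\bar K)$.

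Otherwise take the largest connected solvable normal subgroup $R$. The kernel of $\Ad$ is the centre of $N$. So $R$ is the identity component of the preimage of the radical of $\Ad(N)$, and $R=1$ would make $N$ linear and semisimple. Conjugation by a sharp point commutes with $\partial$. Hence, in a horizontal basis over $\bar K$, the map $\Ad$ is a D-morphism onto a constant linear group. The radical of that group is constant too, so $R$ is a D-subgroup.
\end{proof}

\section{Regular points}

Laurent series fields always carry the derivation $d/dt$.

\begin{definition}
A \emph{differential function field} is a differential field with nonzero derivation that is transcendental and finitely generated, as a differential field, over some differential subfield.
\end{definition}

Examples are $k(x)$, $k(x,e^x)$ and $K_0\langle y\rangle$, for $y$ a differential indeterminate over any $K_0$. A finite extension of a differential function field is again one.

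\begin{definition}
Let $K\subseteq M$ be differential fields. A \emph{regular point} of $M/K$ is a differential embedding $\iota:M\to\Omega((t))$, with $\Omega$ algebraically closed, such that $\iota(K)$ is a dense subfield of $\kappa((t))$ for some subfield $\kappa$ of $\Omega$. It \emph{splits} a finite set $\Sigma\subset K^\alg$ if $\iota|_K$ extends to an embedding $K(\Sigma)\to\kappa((t))$ that maps $\Sigma$ into $\kappa[[t]]$. We say that $M/K$ has \emph{enough regular points} if, for every $\Sigma$, the regular points that split $\Sigma$ induce infinitely many valuations on $K$.
\end{definition}

Note that $\kappa((t))$ is the completion of $K$, so whether $\iota$ splits $\Sigma$ depends only on the valuation induced on $K$. The extension to $K(\Sigma)$ is automatically differential.

\begin{fact}[\cite{Tr}]\label{str}
Let $F$ be a $\Pi$-field that is finitely $\Pi$-generated over a $\Pi$-subfield $K_0$. There are a finitely generated $K_0$-subalgebra $B$ of $F$ and a set $w\subset F$, algebraically independent over $B$, such that $B[w]$ is stable under $\Pi$ and has fraction field $F$.
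\end{fact}

After moving finitely many elements of $w$ into $B$ and localizing, we may assume that $B$ is smooth and contains any given finite subset of $F$. For a height one prime $\q$ of $B$, the localization of $B[w]$ at $\q B[w]$ is then a $\Pi$-stable discrete valuation ring.

\begin{lemma}\label{taylor}
Let $R\supseteq\QQ$ be a discrete valuation ring with a derivation $\d$ and residue map $\rho:R\to\kappa$. Suppose $\d\pi$ is a unit for some non-unit $\pi$. Then the Taylor map
$$a\mapsto\sum_{n\geq 0}\rho(\d^na)\,\frac{t^n}{n!}$$
is a differential homomorphism that identifies $\kappa[[t]]$ with the completion of $R$.
\end{lemma}
\begin{proof}
It is a differential homomorphism by the Leibniz rule, and it induces the identity on $\kappa$. It sends $\pi$ to a uniformizer, so $\pi$ is itself a uniformizer. The assertion follows.
\end{proof}

\begin{proposition}\label{enough} \
\begin{enumerate}
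\item If $K$ is a differential function field, then $K/K$ has enough regular points.
\item Let $(F,\Pi)$ be finitely $\Pi$-generated over its constants $k$. Suppose $x\in F$ and $\d_1x\neq0$, and put $D=(\d_1x)^{-1}\d_1$. Then the extension $(Fk^\alg,D)$ of $(k(x),d/dx)$ has enough regular points.
\end{enumerate}
\end{proposition}
\begin{proof} \

\noindent (1) Let $K_0$ be a subfield as in the definition, and let $K'=K(\Sigma)$. A $\QQ$-vector space is not a finite union of proper subspaces. So there is $x\in K'$, transcendental over $K_0$, with $K'=K(x)$ and $\d x\neq 0$. Choose $B[w]\subseteq K$ as above, with $B$ so large that $B'=B[x]$ is finite \'etale over $B$ and contains $\Sigma$, $\d x$ and $1/\d x$. Then $B'[w]$ is stable under $\d$.

The map $x:\operatorname{Spec}B'\to\mathbb A^1_{K_0}$ is dominant. Hence for all but finitely many $a\in\QQ$ there is a height one prime $\q$ of $B'$ containing $x-a$. Lemma~\ref{taylor}, with $\pi=x-a$, embeds $K'$ densely in some $\kappa((t))$ and maps $\Sigma$ into $\kappa[[t]]$. The resulting valuation is unramified over $K$, since $B'$ is \'etale over $B$. Its residue field extension is trivial, since $B'=B[x]$ and $x\equiv a$ modulo $\q$. So $K$ is also dense in $\kappa((t))$. Different $a$ give different valuations of $K'$, and these restrict to infinitely many valuations of $K$.

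\noindent (2) Choose $B[w]\subseteq F$ over $k$, with $x$, $\d_1x$ and $1/\d_1x$ in $B$. All but finitely many monic irreducible $p\in k[x]$ lie in a height one prime of $B$, and $Dp=dp/dx$ is a unit at such a prime. Lemma~\ref{taylor} gives an embedding $F\to\Omega((t))$, which extends to $Fk^\alg=F\otimes_kk^\alg$. On $k(x)$ it is given by $x\mapsto\theta+t$, where $p(\theta)=0$, and the image of $k(x)$ is dense in $k(\theta)((t))$. Thus all but finitely many places of $k(x)/k$ are induced by regular points of the extension. By (1), infinitely many of them split a given $\Sigma$.
\end{proof}

Any finite collection of D-groups, torsors with connection and morphisms over $K^\alg$ spreads out to smooth schemes over a differentially finitely generated subring $R$ of $K^\alg$. The derivations spread out as well, since on each affine chart they are determined by their values on finitely many generators. Let $\Sigma$ generate $R$ as a differential ring. At a regular point that splits $\Sigma$ we have a differential embedding $R\to\kappa[[t]]$, and so we obtain smooth \emph{models} over $\kappa[[t]]$. The model of $G$ is denoted by $\G$. By enlarging $\Sigma$ we can arrange that given points, isomorphisms and exact sequences extend to the models. We can also arrange that the model of a vector extension is an extension of an abelian scheme by a vector group.

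The Taylor formula lifts each $\kappa$-point of the special fibre of a model to a sharp $\kappa[[t]]$-point. In the same way, a free differential module of finite rank over $\kappa[[t]]$ has a horizontal basis.

If $T$ is a torus, we call $h\in\Lie T$ \emph{generic} if $d\chi(h)\neq0$ for every nontrivial character $\chi$ of $T$ over the algebraic closure.

\begin{lemma}\label{good}
Let $Z$ be a torsor with connection and $N$ a reductive D-group. For suitable $\Sigma$, the following hold at each regular point that splits $\Sigma$.
\begin{enumerate}
\item $Z$ has a sharp point over $\kappa((t))$.
\item The model of $N$ is isomorphic to the constant D-group of a split reductive group over $\kappa$, and a split maximal torus has a generic element over $\kappa$ in its Lie algebra.
\end{enumerate}
\end{lemma}
\begin{proof} \

\noindent (1) Spread out a point of $Z(K^\alg)$, and lift its reduction to a sharp point.

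\noindent (2) Over $K^\alg$, identify the algebraic group $N$ with a split group over $\QQ$, and let $\ell_0$ be the logarithmic derivative of the constant structure. The difference $\ell_0-\ell$ is a regular crossed homomorphism $N\to\Lie N$. It is principal, because $N$ is linearly reductive. So $\ell y=\ell_0y-A+\Ad_yA$ for some $A\in\Lie N$. When $A$ is integral, there is a point $b$ over $\kappa[[t]]$ with $\ell_0b=A$, and $y\mapsto b^{-1}yb$ is the required isomorphism. For the last assertion, put into $\Sigma$ as many $\QQ$-linearly independent algebraic numbers as the rank of $N$. Their images lie in $\kappa$.
\end{proof}

\section{Logarithmic differential equations over Laurent series}

In this section $\Omega$ is algebraically closed, $O=\Omega[[t]]$ and $E=\Omega((t))$.

Let $N$ be a split reductive group with Lie algebra $\n$. Fix a split maximal torus $T$ and a base of the root system. We use three elements of $\n$:
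\begin{itemize}
\item $h$ is a generic element of $\Lie T$;
\item $f$ is a sum of nonzero root vectors, one for the negative of each simple root;
\item $e$ is a sum of nonzero highest root vectors, one for each simple factor.
\end{itemize}
The element $f$ is regular nilpotent, and the only Borel subalgebra containing it is the negative one, $\mathfrak b^-$ (see \cite{Kos}). If $N$ is a torus then $f=e=0$.

\begin{lemma}\label{red}
Let $N$ be a reductive group over $\Omega$ and $A\in\n\otimes E$. Suppose that $(N_E,A)$ reduces over $E$ to a subgroup $S$ of $N$.
\begin{enumerate}
\item If $A\in t^{-2}h+\n[[t]]$, then $S$ contains a maximal torus of $N$.
\item If $A\in t^{-1}f+\n[[t]]$, then $\Lie S$ contains a regular nilpotent element of $\n$.
\item If $A\in t^{-2}f+t^{-1}e+\n[[t]]$, then $S$ lies in no proper parabolic subgroup of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y\subseteq N_E$ be a D-subvariety that is an $S$-torsor.

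\smallskip
\noindent{\bf Claim.} Let $N'$ be a subgroup of $N$ such that $A\in\Lie N'\otimes E$ and $(N'_E,A)$ is full. Then $S$ contains a conjugate of $N'$.
\smallskip

\noindent Take solutions $y\in Y(\bar E)$ and $y'\in N'(\bar E)$ of the equation. Then $y=y'g$ with $g\in N(\Omega)$. The minimal D-subvariety $N'_Eg$ meets $Y$, so it is contained in $Y$. This gives $g^{-1}N'g\subseteq S$, as claimed.

\smallskip
\noindent (1) For $\xi\in\n$ and $j\geq1$, the gauge transformation $\exp(t^j\xi)$ changes $A$ by $t^{j-2}[\xi,h]$ plus terms of higher order. Since $\n=\Lie T\oplus[\n,h]$, a convergent product of such transformations moves $A$ into $\Lie T\otimes E$ and keeps its leading term $t^{-2}h$. If $(T_E,A)$ were not full, then by Lemma~\ref{min} it would reduce to a subgroup of the kernel of a nontrivial character $\chi$. Applying $\chi$, we would get $d\chi(A)=\d p/p$ for some $p\in E^\times$. This is impossible, as $d\chi(A)$ has a double pole. Now apply the claim.

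\noindent (2) We may assume $f\neq0$. This time $\exp(t^j\xi)$ changes $A$ by $t^{j-1}(j\xi+[\xi,f])$ plus terms of higher order. As $f$ is nilpotent, $\xi\mapsto j\xi+[\xi,f]$ is invertible. So we may assume that $A=t^{-1}f$. Since $t^{-1}$ is not a derivative in $E$, this connection is full on the group $\exp(\Omega f)\cong\mathbb G_a$. Apply the claim again.

\noindent (3) Let $P\supseteq S$ be parabolic, with Lie algebra $\p$. The image of $Y$ in $N/P$ is an $E$-point. It is an $O$-point because $N/P$ is proper, and it lifts to some $g\in N(O)$ by Hensel's lemma. Thus $g^{-1}Y\subseteq P_E$. Evaluating $\ell$ at $g^{-1}y$, for a solution $y\in Y(\bar E)$, gives
$$\Ad_{g^{-1}}(A-\ell g)\in\p\otimes E.$$
In this relation we may replace $g$ by $g\,g(0)^{-1}$ and $\p$ by $\Ad_{g(0)}\p$. So assume that $g\equiv\exp(t\xi)$ modulo $t^2$. Since $\ell g$ has no pole, the coefficients of $t^{-2}$ and $t^{-1}$ give
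$$f\in\p\quad\text{and}\quad e-[\xi,f]\in\p.$$
The element $f$ lies in a Borel subalgebra of $\p$, so $\mathfrak b^-\subseteq\p$. In particular $\p$ is the sum of $\Lie T$ and some root spaces. Now $[\xi,f]$ has no component in a highest root space, and so $\p$ contains all the highest root spaces. These generate $[\n,\n]$ as a $\mathfrak b^-$-module. Hence $\p=\n$.
\end{proof}

\begin{lemma}\label{gen}
Let $N$ be a reductive group over an algebraically closed field. A closed subgroup $S$ with all three properties in the conclusions of Lemma~\ref{red} equals $N$.
\end{lemma}
\begin{proof}
We may assume that $N$ is not a torus. By the Borel-Tits theorem \cite{BT}, the normalizer of a nontrivial connected unipotent subgroup lies in a proper parabolic subgroup. So $S^\circ$ is reductive. By the Jacobson-Morozov theorem, a regular nilpotent $f'\in\Lie S$ belongs to an $\mathfrak{sl}_2$-triple $(e',h',f')$ in $\Lie S$. This triple is principal in $\n$. By \cite{Kos}, the centralizer of $h'$ is a Cartan subalgebra $\mathfrak t$. Moreover, for a suitable base, $e'$ and $f'$ have nonzero components in all simple and all negative simple root spaces, respectively. Since $S$ has maximal rank, a Cartan subalgebra of $\Lie S$ containing $h'$ must be $\mathfrak t$. So $\Lie S$ contains $\mathfrak t$ and all these root spaces, which together generate $\n$.
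\end{proof}

Each of the three properties is unaffected by extending the algebraically closed ground field. The first is an equality of ranks. The second says that $\Lie S$ meets the regular nilpotent orbit, and the third says that $S$ has no fixed point on any of finitely many flag varieties.

We turn to vector extensions, which need not be constant over $E$.

\begin{lemma}\label{res}
Let $\N$ be a commutative D-group scheme over $O$ that is an extension of an abelian scheme by a vector group, and let $N=\N_E$.
\begin{enumerate}
\item Let $X\in\Lie\N$ be horizontal and $A\in t^{-1}X+\Lie\N$. If $(N,A)$ reduces over $E$ to a D-subgroup $S$, then $X\in\Lie S$.
\item $N^\sharp(E^\alg)\subseteq\N(O)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use coordinates given by a horizontal basis of $\Lie\N$, so that $\partial=d/dt$. Let $y\in N(E^\alg)$. By Puiseux's theorem it is rational over the fraction field of $O_n=\Omega[[t^{1/n}]]$ for some $n$. Its image in the abelian scheme is an $O_n$-point, which lifts to $y_0\in\N(O_n)$ by Hensel's lemma. So $y=y_0u$ with $u$ in the vector subgroup. The derivation maps $O_n$ into $t^{1/n-1}O_n$. By the definition of $\ell$ and by (\ref{vec}), we get
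\begin{equation}\label{puis}
\ell y=\ell y_0+\partial u,\qquad \ell y_0\in t^{1/n-1}\Lie\N\otimes O_n.
\end{equation}
In particular, the coefficient of $t^{-1}$ in $\ell y$ is zero.

\noindent (1) Let $Y$ be the $S$-torsor. Take any $y\in Y(E^\alg)$ and a solution $y'\in Y(\bar E)$. Then $A-\ell y=\ell(y'y^{-1})$ lies in $\Lie S\otimes E^\alg$, and its coefficient of $t^{-1}$ is $X$. The submodule $\Lie S$ is spanned by constant vectors, so it contains $X$.

\noindent (2) If $\ell y=0$, then (\ref{puis}) shows that the coordinates of $u$ lie in $O_n$. So $y\in\N(O_n)$. A conjugate $y'$ of $y$ over $E$ is sharp and has the same reduction. In an affine chart, both solve a system $\d y=F(y)$ with $F$ polynomial over $O$. If $y-y'$ had finite valuation $c>0$, its derivative would have valuation $c-1$, whereas $F(y)-F(y')$ has valuation at least $c$. So $y=y'$, and $y\in\N(O)$.
\end{proof}

The next proposition is immediate for constant groups. Its general case is needed only for Theorem~\ref{pillay}.

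\begin{proposition}\label{sharp}
Let $G$ be a D-group over a differential function field $K$. Then $K^\sharp/K$ has enough regular points.
\end{proposition}
\begin{proof}
A regular point $K\to E$ extends to an embedding $\bar K\to\bar E$, which maps $k^\alg$ into $\Omega$. By Proposition~\ref{enough}, it therefore suffices to prove the following.

\smallskip
\noindent{\bf Claim.} For each D-group $G$ over $K^\alg$ there is $\Sigma$ such that $G^\sharp(\bar E)\subseteq\G(O)$ at every regular point that splits $\Sigma$.
\smallskip

\noindent If the claim holds for a normal D-subgroup $G'$ and for $G/G'$, it holds for $G$. Indeed, the image of $a\in G^\sharp(\bar E)$ in $G/G'$ is a sharp $O$-point. The fibre of $\G$ above that point has a sharp $O$-point $b$, and $b^{-1}a$ is a sharp point of $G'$. The claim holds for finite groups, for vector groups, and (by Lemma~\ref{good}) for reductive groups, as their models are constant. By Lemma~\ref{dev} and induction on dimension, we may assume that $G$ is a vector extension
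$$0\to U\to G\to B\to0,\qquad B\neq0,$$
with no proper nontrivial connected D-subgroup over $K^\alg$.

We first check that it has none over $\bar E$. Let $B_1\neq0$ be an abelian subvariety of $B_{\bar E}$, and let $G_1$ be its preimage. Both are defined over $K^\alg$, by the rigidity of abelian subvarieties. The torsion points of $G_1$ are infinite in number, and they are sharp because $\ell$ is a homomorphism to a vector space. By our assumption they are dense in $G$. A subgroup $H$ with image $B_1$ contains these points, since $G_1/H$ is a vector group, and so $H=G$. On the other hand, by (\ref{vec}), the D-subgroups of $U$ are the submodules of $\g$ contained in $U$. The largest is the intersection of the spaces
$$U_0=U,\qquad U_{j+1}=\ker(\partial:U_j\to\g/U_j).$$
These are kernels of linear maps, so they are defined over $K^\alg$, and their intersection is zero.

Now let $a\in G^\sharp(\bar E)$, and let $Y$ be its Zariski locus over $E^\alg$. We use the jet space argument of Pillay and Ziegler \cite{PZ}. The irreducible D-subvariety $H=a^{-1}Y$ contains the identity, and the image of its ideal in $(\m/\m^j)\otimes\bar E$ is a differential submodule. As $\m/\m^j$ has a horizontal basis over $O$, this submodule is defined over $E$. This holds for all $j$, so $H$ is defined over $E$ by Krull's intersection theorem. Since $aH=Y$ and $a$ is generic, $yH=Y$ for all $y\in Y$. It follows that $H$ is a subgroup, so $H$ is trivial or equal to $G$.

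If $H=G$, then $a$ is Zariski generic over $E^\alg$. By quantifier elimination, a formula isolating its type would hold at all sharp points of a nonempty Zariski open set. This is absurd, as that set contains torsion points. So $H$ is trivial and $a\in G(E^\alg)$. Lemma~\ref{res}~(2) finishes the proof.
\end{proof}

\section{Perturbing a connection}

\begin{theorem}\label{main}
Suppose $M/K$ has enough regular points. Let $G$ be a D-group over $K$, let $N$ be a connected normal D-subgroup, and let $\nabla$ be a connection on a $G$-torsor $Z$ over $K$. Then there is $\alpha\in\ad_N(Z)$ with the following property: if $\nabla+\alpha$ reduces over $M$ to a D-subgroup $H$ with $HN_M=G_M$, then $H=G_M$.
\end{theorem}
\begin{proof}
We use induction on $\dim N$. Suppose first that $N$ is neither reductive nor a vector extension. The subgroup $N'$ given by Lemma~\ref{dev} is normal in $G$. Apply the induction hypothesis to $N/N'$ and the torsor $Z/N'$, and lift the resulting element to $\alpha_1\in\ad_N(Z)$. Apply it again to $N'$ and $\nabla+\alpha_1$, obtaining $\alpha_2\in\ad_{N'}(Z)$. Adding $\alpha_2$ does not change the connection on $Z/N'$. So, for $\alpha=\alpha_1+\alpha_2$ and $H$ as in the statement, the first choice gives $HN'_M=G_M$, and the second gives $H=G_M$.

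In the two remaining cases we choose finitely many regular points $\iota_i:M\to E_i$ that split a sufficiently large $\Sigma$ and induce distinct valuations on $K$. Let $K_i=\kappa_i((t))$ be the completions, and let $\N_i$ be the model of $N$ over $\kappa_i[[t]]$. By Lemma~\ref{good} there are points $z_i\in Z(K_i)$ that are sharp for $\nabla$. We will specify elements $A_i\in\Lie N\otimes K_i$. By weak approximation in the finite-dimensional $K$-vector space $\ad_N(Z)$, there is then $\alpha$ with
$$\alpha_{z_i}\in A_i+\Lie\N_i\quad\text{for all }i.$$

Suppose that $Y$ is a D-subvariety of $(Z_M,\nabla+\alpha)$ and a torsor under $H$, where $HN_M=G_M$. Put $S=H\cap N_M$. The equality $HN_M=G_M$ shows that $Y_{E_i}$ meets $z_iN_{E_i}$, and the intersection is an $S_{E_i}$-torsor. By (\ref{fibre}),
\begin{equation}\label{loc}
(N_{E_i},\alpha_{z_i})\text{ reduces over $E_i$ to }S_{E_i}.
\end{equation}
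It remains to choose the $A_i$ so that (\ref{loc}) forces $S=N_M$.

If $N$ is reductive, we use three points. At each we identify $\N_i$ with a constant split group as in Lemma~\ref{good}, and we take
$$A_1=t^{-2}h,\qquad A_2=t^{-1}f,\qquad A_3=t^{-2}f+t^{-1}e.$$
The D-subgroup $S_{E_i}$ is constant under this identification. By Lemma~\ref{red}, it has the $i$-th of the three properties listed there. Hence $S$ has all three over $M^\alg$, and $S=N_M$ by Lemma~\ref{gen}.

If $N$ is a vector extension, we use $n=\dim N$ points. We take $A_i=t^{-1}X_i$, with horizontal $X_i\in\Lie\N_i$ chosen successively as follows. Let $V_i$ denote the smallest $M$-subspace of $\Lie N_M$ whose extension along $\iota_i$ contains $X_i$. The horizontal vectors span $\Lie N\otimes E_i$. So, as long as $V_1+\dots+V_{i-1}$ is a proper subspace, we can choose $X_i$ outside its extension along $\iota_i$. Then $V_1+\dots+V_n=\Lie N_M$. These choices do not depend on $\alpha$. By (\ref{loc}) and Lemma~\ref{res}~(1), $\Lie S$ contains every $V_i$. As $N$ is connected, $S=N_M$.
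\end{proof}

\section{The inverse problem}

Let $K$ have constants $k$. An \emph{embedding problem} consists of a surjection $G\to Q$ of algebraic groups over $k$, with kernel $N$, and a strongly normal extension $L$ of $K$ with Galois group $Q$. A \emph{solution} is a strongly normal extension with group $G$ that contains $L$ and for which restriction to $L$ is the given surjection. The problem is \emph{split} if $G\to Q$ has a homomorphic section over $k$. Write $L=K(W)$ as in Proposition~\ref{sn}. A \emph{lift} of $W$ is a $G$-torsor $Z$ over $K$ with an isomorphism of $Q$-torsors $Z/N\cong W$. This last notion does not involve the derivation.

\begin{theorem}\label{embed}
Let $K$ be a differential function field with constants $k$. An embedding problem has a solution if and only if $W$ has a lift $Z$ that is connected over $Kk^\alg$. In fact, every such lift carries a connection for which $K(Z)$ is a solution.
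\end{theorem}
\begin{proof}
Suppose $K(Z)$ is a solution, with $Z$ as in Proposition~\ref{sn}. Then $Z$ is connected over $Kk^\alg$. The isomorphism of torsors $Z/N\to W$ that matches their generic points is invariant under the Galois group, so it is defined over $K$. Thus $Z$ is a lift.

Conversely, let $Z$ be a lift that is connected over $M=Kk^\alg$. Since $\ad(Z)\to\ad(W)$ is surjective, the connection on $W$ lifts to a connection $\nabla$ on $Z$. By Proposition~\ref{sharp}, $M/K$ has enough regular points. Apply Theorem~\ref{main} to $N^\circ$, obtaining $\alpha$. Suppose $Y$ is a D-subvariety of $(Z_M,\nabla+\alpha)$ and a torsor under $H$. Its image in $W_M$ is a nonempty D-subvariety, so $H$ maps onto $Q_M$. Hence $HN_M^\circ$ has finite index in $G_M$ and contains $G_M^\circ$. Also $YG_M^\circ$ is open and closed in $Z_M$, so $HG_M^\circ=G_M$. Thus $HN_M^\circ=G_M$, and therefore $H=G_M$. By Lemma~\ref{min}, $\nabla+\alpha$ is full over $M$. Now apply Proposition~\ref{sn}.
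\end{proof}

\begin{corollary}\label{inv}
Let $K$ be a differential function field with constants $k$.
\begin{enumerate}
\item An algebraic group $G$ over $k$ is a Galois group over $K$ if and only if some $G$-torsor over $K$ is connected over $Kk^\alg$.
\item Every connected algebraic group over $k$ is a Galois group over $K$.
\item Every split embedding problem with connected kernel has a solution.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) take $Q=1$, and for (2) use the trivial torsor. In (3), the torsor induced from $W$ by the section is a lift. It is connected over $Kk^\alg$ because $W$ and $N$ are.
\end{proof}

With several derivations a connection must be integrable. We ensure this by pulling it back from a line.

\begin{theorem}\label{partial}
Let $(F,\Pi)$ be a differential field that is finitely $\Pi$-generated over its field of constants $k$, with $F\neq k$. Every algebraic group $G$ over $k$ that is a Galois group over $k(x)$ is the Galois group of a strongly normal extension of $F$. In particular, every connected algebraic group over $k$ is.
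\end{theorem}
\begin{proof}
We may assume that $x\in F$ and $\d_1x\neq0$. Put $M=Fk^\alg$ and $D=(\d_1x)^{-1}\d_1$. Let $Z$ be a $G$-torsor over $k(x)$ that is connected over $k^\alg(x)$. Its quotient by $G^\circ$ defines a finite Galois extension $F_1$ of $k^\alg(x)$. By Fact~\ref{str}, the algebraic closure of $k^\alg(x)$ in $M$ is a finite extension; let $F_2$ be its Galois closure. After pulling $Z$ back by a suitable element of $PGL_2(\QQ)$, we may assume that $F_1$ and $F_2$ have no common branch point. Since $\mathbb P^1$ is simply connected, $F_1\cap F_2=k^\alg(x)$. So $Z_M$ is connected.

By Proposition~\ref{enough}~(2) and Theorem~\ref{main}, there is a connection $\nabla$ on $Z$ that reduces over $(M,D)$ to no proper D-subgroup $H$ with $HG_M^\circ=G_M$. Extend each $\d_i$ to $Z_F$ by setting
$$\d_i\phi=(\d_ix)\,\nabla\phi$$
for local functions $\phi$ on $Z$. This is consistent with the action of $\d_i$ on $k(x)$. The extensions are $G$-invariant, and they commute because
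$$\d_i\d_j\phi=(\d_i\d_jx)\,\nabla\phi+(\d_ix)(\d_jx)\,\nabla^2\phi.$$
So we have a connection with respect to $\Pi$. If it reduces over $(M,\Pi)$ to $H$, then $\nabla$ reduces to $H$ over $(M,D)$. Moreover $HG_M^\circ=G_M$, as $Z_M$ is connected. Hence $H=G_M$. We conclude by Lemma~\ref{min} and Proposition~\ref{sn}, which were proved for any $\Pi$.
\end{proof}

To construct torsors under disconnected groups we need two results from algebra. Recall that $k$ is \emph{large} if every smooth $k$-curve with a $k$-point has infinitely many.

\begin{fact}\label{fin} \
\begin{enumerate}
\item {\rm(Borel-Serre; see \cite{Br}, Theorem 1.1)} An algebraic group over a field has a finite subgroup, defined over that field, that meets every geometric component.
\item {\rm(\cite{Pop}, \cite{HJ})} If $k$ is large, every finite split embedding problem of classical Galois theory over $k(x)$ has a proper regular solution. In terms of torsors: for each finite group scheme $\Gamma$ over $k(x)$ and each finite extension $K'$ of $k(x)$, there is a $\Gamma$-torsor over $k(x)$ that is connected over $K'k^\alg$.
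\end{enumerate}
\end{fact}

For the translation in (2), enlarge $K'$ to a Galois extension that splits $\Gamma$. A solution with group $\Gamma(K')\rtimes\operatorname{Gal}(K'/k(x))$ is then a cocycle with values in $\Gamma$, and being proper and regular says that this cocycle is surjective on the absolute Galois group of $K'k^\alg$.

\begin{corollary}\label{large} \
\begin{enumerate}
\item If every finite group scheme over $k$ is a Galois group over $k(x)$, then so is every algebraic group over $k$.
\item If $k$ is large, every split embedding problem over $k(x)$ has a solution. In particular, every algebraic group over $k$ is a Galois group over $k(x)$, and over each field $F$ as in Theorem~\ref{partial}.
\end{enumerate}
\end{corollary}
\begin{proof} \

\noindent (1) Take $\Gamma\leq G$ as in Fact~\ref{fin}~(1). A $\Gamma$-torsor that is connected over $k^\alg(x)$ induces a $G$-torsor with the same property.

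\noindent (2) Put $K=k(x)$, and let $Z_0$ be the lift of $W$ induced by the section. The automorphisms of $Z_0$ that induce the identity on $W$ constitute a $K$-form of $N$, which acts transitively on the fibres of $Z_0\to W$. Choose a finite subgroup $\Gamma$ of it that meets every component. Let $K'$ be a finite extension over which $\Gamma$ is split and $Z_0$ has a point. Twist $Z_0$ by a $\Gamma$-torsor that is connected over $K'k^\alg$. The result $Z$ is again a lift of $W$.

The absolute Galois group of $K'k^\alg$ acts on the geometric components of $Z$ through a surjection onto $\Gamma(K')$. It is therefore transitive on those above any given geometric component of $W$. As $W$ is connected over $Kk^\alg$, so is $Z$. Apply Theorem~\ref{embed}.
\end{proof}

The \emph{absolute differential Galois group} of a differential field with algebraically closed constants is the Galois group of the compositum of its Picard-Vessiot extensions.

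\begin{corollary}
Let $K$ be a countable differential function field, and let $C$ be the field of constants of $K^\alg$. The absolute differential Galois groups of $K^\alg$ and $C(x)^\alg$ are isomorphic.
\end{corollary}
\begin{proof}
Consider an embedding problem over $K^\alg$ with $G$ connected. It descends to a finite extension of $K$ over which $W$ is trivial. There the trivial $G$-torsor gives a solution, by Theorem~\ref{embed}. Its connection remains full over $K^\alg$, because finitely many conjugates of a proper subvariety cannot cover $G$. So each surjection from the absolute group onto $Q$ lifts to a surjection onto $G$, whenever $G$ is connected and linear. The same holds for $C(x)^\alg$.

Each of the two absolute groups is the inverse limit of a sequence of connected linear algebraic groups. Starting from the trivial group, enlarge a common quotient alternately on the two sides, each time using the lifting property on the other side. We can exhaust both sequences in this way, and the limit is an isomorphism.
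\end{proof}

Finally we consider generalized strongly normal extensions, as defined in \cite{Pi} and in \cite{LS}, \S2. In the ordinary case their Galois groups are finite-dimensional, and over an algebraically closed base they are connected.

\begin{theorem}\label{pillay}
Let $K$ be a differential function field.
\begin{enumerate}
\item For every connected D-group $G$ over $K$ there is $A\in\Lie G$, defined over $K$, such that the equation $\ell y=A$ has Galois group $G^\sharp$ over $K^\sharp$.
\item A connected finite-dimensional differential algebraic group $\Gamma$ over $K^\alg$ is the Galois group of a generalized strongly normal extension of $K^\alg$ if and only if $\Gamma(K^\alg)=\Gamma(\bar K)$.
\end{enumerate}
\end{theorem}
\begin{proof} \

\noindent (1) By Proposition~\ref{sharp}, Theorem~\ref{main} applies with $M=K^\sharp$, $N=G$ and $Z$ the trivial torsor. With Lemma~\ref{min} it gives $A$ such that $(G,A)$ is full over $K^\sharp$. So all solutions are Zariski generic and have the same type over $K^\sharp$. The Galois group is the stabilizer in $G^\sharp$ of the set of realizations of this type (see the proof of Proposition 5.8 in \cite{LS}). It is therefore all of $G^\sharp$.

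\noindent (2) The condition is necessary by \cite{LS}, Theorem 2.5~(6). Conversely, $\Gamma\cong G^\sharp$ for a connected D-group $G$ over $K^\alg$ (\cite{LS}, Theorem 4.6, with $\Delta=\emptyset$). Replacing $K$ by a finite extension, we may assume that $G$ is defined over $K$. The condition says that $K^\sharp\subseteq K^\alg$ and that $K^\alg$ is $G$-closed. Since $G$ is connected, the connection found in (1) stays full over $K^\alg$. As in (1), its Galois group there is $G^\sharp$.
\end{proof}

\section{Examples}

For reductive groups the construction is completely explicit.

\begin{example}
Let $G$ be a reductive group over any field $k$. Choose a finite extension $k'=k(\theta)$ over which $G$ splits and the elements $h$, $f$, $e$ of Section 3 are defined. Put
$$B=\frac{h}{(x-\theta)^2}+\frac{f}{x-\theta-1}+\frac{f}{(x-\theta-2)^2}+\frac{e}{x-\theta-2},$$
and let $A\in\g\otimes k(x)$ be the trace of $B$ from $k'(x)$ to $k(x)$. Distinct conjugates of $\theta$ have the same trace, so they do not differ by an integer. Hence $A$ and $B$ have the same polar parts at $\theta$, $\theta+1$ and $\theta+2$. By Lemmas~\ref{min}, \ref{red} and \ref{gen}, the equation $dy/dx=Ay$ gives a Picard-Vessiot extension of $k(x)$ with Galois group $G$.

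For instance, let $G=SU_2$ be the group over $\QQ$ of Hamilton quaternions of norm one. We can take $\theta=i$. Then $A=B-B^*$, where $B^*$ is obtained by transposing and conjugating the coefficients, and
$$B=\begin{pmatrix}(x-i)^{-2}&(x-2-i)^{-1}\\[2pt] (x-1-i)^{-1}+(x-2-i)^{-2}&-(x-i)^{-2}\end{pmatrix}.$$
\end{example}

\begin{example}
Let $K=\CC(x)$, and consider Pillay's non-constant D-group \cite{Pi2}, namely $G=\mathbb G_m\times\mathbb G_a$ with sharp points given by $\d u=uv$ and $\d v=0$. Here $K^\sharp=\CC(x,e^{cx}:c\in\CC)$. The proof of Theorem~\ref{main} asks for a simple pole in the quotient $\mathbb G_a$, and then for a double pole at another place in the subgroup $\mathbb G_m$. So the system
$$\d u=u\Big(v+\frac1{(x-1)^2}\Big),\qquad \d v=\frac1x$$
has Galois group $G^\sharp$ over $K^\sharp$.
\end{example}

The last example shows that the criterion of Theorem~\ref{embed} for embedding problems is special to one derivation.

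\begin{example}
Let $K=\CC(x,y)$ with its two partial derivatives, and let $L=K(\log x,\log y)$. Then $Q=\mathbb G_a^2$. Let $G\to Q$ be the abelianization of the group of unipotent upper triangular $3\times3$ matrices. All torsors under these groups are trivial, so $W$ has a connected lift. A solution of the embedding problem would give a matrix of rational $1$-forms
$$\omega=\begin{pmatrix}0&dx/x&\eta\\0&0&dy/y\\0&0&0\end{pmatrix}$$
with $d\omega=\omega\wedge\omega$. This says that $d\eta=x^{-1}y^{-1}\,dx\wedge dy$. It is impossible, since a partial derivative in $\CC((x))((y))$ has no term in $x^{-1}y^{-1}$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BHH}
A. Bachmayr, D. Harbater and J. Hartmann.
\newblock Differential Galois groups over Laurent series fields.
\newblock Proc. London Math. Soc. 112, pp.455-476, 2016.

\bibitem{BHHP}
A. Bachmayr, D. Harbater, J. Hartmann and F. Pop.
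\newblock Large fields in differential Galois theory.
\newblock J. Inst. Math. Jussieu 20, pp.1931-1946, 2021.

\bibitem{BHHW}
A. Bachmayr, D. Harbater, J. Hartmann and M. Wibmer.
\newblock Differential embedding problems over complex function fields.
\newblock Doc. Math. 23, pp.241-291, 2018.

\bibitem{BP}
D. Bertrand and A. Pillay.
\newblock A Lindemann-Weierstrass theorem for semi-abelian varieties over function fields.
\newblock J. Amer. Math. Soc. 23, pp.491-533, 2010.

\bibitem{BT}
A. Borel and J. Tits.
\newblock \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I.
\newblock Invent. Math. 12, pp.95-104, 1971.

\bibitem{Br}
M. Brion.
\newblock On extensions of algebraic groups with finite quotient.
\newblock Pacific J. Math. 279, pp.135-153, 2015.

\bibitem{CMS}
W. Cook, C. Mitschi and M. Singer.
\newblock On the constructive inverse problem in differential Galois theory.
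\newblock Comm. Algebra 33, pp.3639-3665, 2005.

\bibitem{Dy}
T. Dyckerhoff.
\newblock The inverse problem of differential Galois theory over the field $\mathbb R(z)$.
\newblock arXiv:0802.2897.

\bibitem{FW}
R. Feng and M. Wibmer.
\newblock Differential Galois groups, specializations and Matzat's conjecture.
\newblock arXiv:2209.01581.

\bibitem{FG}
E. Frenkel and B. Gross.
\newblock A rigid irregular connection on the projective line.
\newblock Ann. of Math. 170, pp.1469-1512, 2009.

\bibitem{HJ}
D. Haran and M. Jarden.
\newblock Regular split embedding problems over function fields of one variable over ample fields.
\newblock J. Algebra 208, pp.147-164, 1998.

\bibitem{Ha}
J. Hartmann.
\newblock On the inverse problem in differential Galois theory.
\newblock J. reine angew. Math. 586, pp.21-44, 2005.

\bibitem{Ko}
E. R. Kolchin.
\newblock Differential algebra and algebraic groups.
\newblock Academic Press, 1973.

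\bibitem{Kos}
B. Kostant.
\newblock The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group.
\newblock Amer. J. Math. 81, pp.973-1032, 1959.

\bibitem{Kov}
J. Kovacic.
\newblock The inverse problem in the Galois theory of differential fields.
\newblock Ann. of Math. 89, pp.583-608, 1969.

\bibitem{LS}
O. Le\'on S\'anchez.
\newblock Relative D-groups and differential Galois theory in several derivations.
\newblock Trans. Amer. Math. Soc. 367, pp.7613-7638, 2015. Numbering as in the arXiv version of July 2013.

\bibitem{LM}
O. Le\'on S\'anchez and D. Meretzky.
\newblock Parameterized D-torsors in differential Galois theory.
\newblock arXiv:2603.03658.

\bibitem{MP}
D. Marker and A. Pillay.
\newblock Differential Galois theory III: some inverse problems.
\newblock Illinois J. Math. 41, pp.453-461, 1997.

\bibitem{MS}
C. Mitschi and M. Singer.
\newblock Connected linear groups as differential Galois groups.
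\newblock J. Algebra 184, pp.333-361, 1996.

\bibitem{Pi}
A. Pillay.
\newblock Differential Galois theory I.
\newblock Illinois J. Math. 42, pp.678-699, 1998.

\bibitem{Pi2}
A. Pillay.
\newblock Algebraic D-groups and differential Galois theory.
\newblock Pacific J. Math. 216, pp.343-360, 2004.

\bibitem{PZ}
A. Pillay and M. Ziegler.
\newblock Jet spaces of varieties over differential and difference fields.
\newblock Selecta Math. 9, pp.579-599, 2003.

\bibitem{Pop}
F. Pop.
\newblock Embedding problems over large fields.
\newblock Ann. of Math. 144, pp.1-34, 1996.

\bibitem{Tr}
M. Tressl.
\newblock A structure theorem for differential algebras.
\newblock Banach Center Publ. 58, pp.201-206, 2002.

\bibitem{TT}
C. Tretkoff and M. Tretkoff.
\newblock Solution of the inverse problem of differential Galois theory in the classical case.
\newblock Amer. J. Math. 101, pp.1327-1332, 1979.

\end{thebibliography}

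\end{document}
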